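# The Ax–Schanuel theorem for the Gamma function, and the differential independence of Γ and ζ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an Ax–Schanuel theorem, with derivatives, for Euler's Gamma function at arbitrary holomorphic arguments. The hypothesis on the arguments is necessary and sufficient. The theorem holds jointly with the exponential function and with the Riemann zeta function at one arbitrary argument. It follows that the Schanuel-type conjecture for Γ of Eterović and Padgett holds outside a countable set of complex numbers. It also follows that Γ and ζ are differentially independent, which answers a question of Markus.

## 1. Introduction

### 1.1 Two problems and the known results

Ax [Ax] proved that if holomorphic functions $u_1,\dots,u_p$ are $\mathbb Q$-linearly independent modulo constants, then $\operatorname{trdeg}_{\mathbb C}\mathbb C(u,e^u)\ge p+\operatorname{rank}(u)$. Here rank means the generic rank of the Jacobian matrix. His proof rests on the differential equation of the exponential. By Hölder's theorem, Γ satisfies no algebraic differential equation.

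Eterović and Padgett [EP, §2] point out that no Ax–Schanuel theorem is known for Γ. Following suggestions of Kirby, they propose conjectures of Schanuel and Ax–Schanuel type. The first says that for complex numbers with $z_j\notin\mathbb Qz_l+\mathbb Q$ $(j\ne l)$,
$$\operatorname{trdeg}_{\mathbb Q}\mathbb Q(z_1,\dots,z_n,\Gamma(z_1),\dots,\Gamma(z_n))\ge n.\tag{1.1}$$

The strongest functional results I know of are the following.

- Hardouin [Ha] treats the arguments $az+b_j$.
- Di Vizio and Pellarin [DP] prove the differential independence of the functions $\Gamma(z-\xi_j(z))$, where the $\xi_j$ are distinct modulo $\mathbb Z$ and algebraic over the 1-periodic meromorphic functions.
- Eterović, Padgett and Zhao [EPZ] classify the algebraic varieties $V$ for which $\Gamma(V)$ lies in a variety of the same dimension. They also classify those over which the graph of Γ lies in a variety of dimension $2\dim V$. Sheth [Sh] deduces a real analogue.

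None of these allows arbitrary analytic arguments, and they leave even the case of algebraic arguments (Ax–Lindemann) open.

The second problem is due to Markus [Ma]. He proved that $\Gamma(z)$ and $\zeta(\sin2\pi z)$ are differentially independent, and asked whether Γ and ζ are. The results known to me restrict how Γ enters the equation. Li and Ye [LY] allow $\Gamma,\Gamma',\Gamma''$. Wang, Liu and Li [WLL], extending Han and Liu [HL], allow Γ and two of its derivatives. Lü [Lü] treats "distinguished" polynomials.

### 1.2 Results

Let $z_1,\dots,z_n$ lie in a field of characteristic zero, but not in $\mathbb Q$. Call $z_j$ and $z_l$ *related* if $z_l=az_j+b$ with $a,b\in\mathbb Q$. In each class of related elements, write $z_j=q_jw+b_j$ with a common $w$, with $q_j\in\mathbb Z\setminus\{0\}$ and $b_j\in\mathbb Q$.

The tuple is **free** if, in each class, the indicator functions of the finite sets
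$$\{r\in\mathbb Q/\mathbb Z: q_jr\equiv b_j \bmod \mathbb Z\}$$
are linearly independent. Up to sign, these sets describe the values of $w$ at which $z_j$ is an integer, so the choice of $w$ is immaterial.

Pairwise unrelated tuples are free, and so is $(w,2w)$. The tuples $(w,w+1)$, $(w,1-w)$ and $(w,w+\frac12,2w)$, which occur in the classical functional equations, are not free.

**Theorem 1.1.** *Let $z_1,\dots,z_n,s$ be nonconstant holomorphic functions on a connected open set $U\subset\mathbb C^d$. Let $u_1,\dots,u_p$ $(p\geq0)$ be holomorphic on $U$ and $\mathbb Q$-linearly independent modulo constants. If $(z_1,\dots,z_n)$ is free, then for every $K\ge1$,*
$$\operatorname{trdeg}_{\mathbb C}\mathbb C\big(z,s,u,e^{u},\Gamma^{(k)}(z_j),\zeta^{(k)}(s):1\le j\le n,\ 0\le k<K\big)\ \ge\ (n+1)K+p+\operatorname{rank}(z,s,u).$$
*If the tuple is not free, the inequality fails for all large $K$.*

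Taking $s=z_1$ and discarding $K$ generators gives the statement without ζ. For algebraic arguments, this is the Ax–Lindemann theorem for Γ with derivatives.

**Corollary 1.2.** *Let $V\subset\mathbb C^{2n}$ be an algebraic variety, and let $Z$ be an irreducible analytic component of its intersection with the graph of $z\mapsto(\Gamma(z_1),\dots,\Gamma(z_n))$. If $\dim Z>\dim V-n$, then on $Z$ some $z_j$ is constant or two of the $z_j$ are related.*

This is to (1.1) what Ax's theorem is to Schanuel's conjecture.

**Corollary 1.3.** *There is a countable set $\Sigma\subset\mathbb C$ such that (1.1) holds, with $n+1$ in place of $n$, for all $n\geq1$ and all pairwise unrelated $z_1,\dots,z_n\in\mathbb C\setminus\Sigma$.*

**Corollary 1.4.** *Let $z_1,\dots,z_n,s$ be nonconstant differentially algebraic holomorphic functions on a disc, with $(z_1,\dots,z_n)$ free. Then $\Gamma(z_1),\dots,\Gamma(z_n),\zeta(s)$ are differentially independent over the field of differentially algebraic meromorphic functions on the disc. In particular, Γ and ζ are differentially independent over $\mathbb C(z)$.*

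We do not treat several arguments of ζ. Our results also do not contain that of [DP], whose base field includes arbitrary periodic functions.

### 1.3 Method

The key idea of [EPZ] is to follow a supposed relation to infinity. There Γ is exponentially close to a pattern governed by its lattice of poles. Algebraic functions cannot produce exponentially small errors, so the relation must respect the lattice exactly and is therefore $\mathbb Q$-affine.

Our Proposition 3.4 resembles this principle, in dual form. The lattice appears as the singularities $2\pi im$ of the Borel transform of Stirling's series, that is, through the exponentials $e^{-2\pi imz}$. Series of Gevrey type zero take the place of algebraic functions.

Arbitrary analytic arguments need two further steps. In §5, valuation theory reduces an arbitrary end of an analytic set to a question about formal power series. In §4, we show that a formal counterexample of maximal dimension contains a curve of Gevrey type zero.

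Section 3 is guided by Écalle's alien derivatives, although it does not use them. Stokes phenomena were used earlier to prove transcendence over convergent series, for solutions of differential equations, in [RSS].

## 2. Almost independence

The *defect* over a field $F$ of a finite family $\mathbf a$ is $\#\mathbf a-\operatorname{trdeg}_FF(\mathbf a)$. A countable family is **almost independent** over $F$ if its finite subfamilies have bounded defect. The following facts come from the additivity of transcendence degree.

- **(A1)** Almost independence passes to subfamilies and to smaller base fields. It is unaffected by adding finitely many members, or by a base extension of finite transcendence degree.
- **(A2)** If $\mathbf a$ is almost independent over $F$, and $\mathbf b$ is almost independent over $F(\mathbf a)$, then $(\mathbf a,\mathbf b)$ is almost independent over $F$.
- **(A3)** Let $\mathbf a$ be almost independent over $F$, and let $\operatorname{trdeg}(F'/F)<\infty$. If the $\lambda_\beta$ are linearly independent linear forms over $F'$ and $c_\beta\in F'$, then $(\lambda_\beta(\mathbf a)+c_\beta)_\beta$ is almost independent over $F$.

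For a tuple $v$, let $J_f(v)=(f^{(k)}(v_j))_{j,\,k\ge0}$. We call its members the *jets* of $f$ at $v$.

A tuple is **reduced** if every relation $z_l=az_j+b$ with $l\ne j$ and $a,b\in\mathbb Q$ has $a=1$ and $b\notin\mathbb Z$.

We work with $T=(\log\Gamma)''$. It satisfies
$$T(z+1)=T(z)-z^{-2},\qquad T(z)+T(1-z)=\frac{\pi^2}{\sin^2\pi z},\qquad T(qz)=q^{-2}\sum_{a=0}^{q-1}T(z+a/q)\quad(q\ge1).$$
Consequently, if $z=qw+b$ with $q\in\mathbb Z\setminus\{0\}$ and $b\in\mathbb Q$, then for all $k\geq0$,
$$T^{(k)}(z)-\operatorname{sgn}(q)\,q^{-k-2}\sum_{\substack{0\le r<1\\ qr-b\in\mathbb Z}}T^{(k)}(w+r)\ \in\ \mathbb Q(w)+\mathbb C[\cot\pi z].\tag{2.1}$$

## 3. Stirling's series along curves of Gevrey type zero

### 3.1 The series

Put $\varphi(z)=\sum a_\nu z^{-\nu-1}$, where the Borel transform $\sum a_\nu\xi^\nu/\nu!$ equals $\xi/(1-e^{-\xi})$. By Stirling's formula, $\varphi^{(k)}$ is the asymptotic expansion of $T^{(k)}$, uniformly in $|\arg z|\le3\pi/4$.

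The Borel transform has simple poles at $\omega_m=2\pi im$ $(m\ne0)$, with residue $\omega_m$. Euler's series $\mathcal E(u)=\sum_{\nu\ge0}\nu!\,u^{-\nu-1}$ satisfies $\mathcal E'=-\mathcal E+1/u$, and $-\omega\mathcal E(\omega z)$ has Borel transform $\omega/(\xi-\omega)$. For an integer $M\ge1$, put
$$\varphi_M=\varphi+\sum_{0<|m|<M}\omega_m\mathcal E(\omega_mz),$$
so that $\varphi_1=\varphi$. Then
$$\varphi^{(k)}\equiv\varphi_M^{(k)}+\sum_{0<|m|<M}(-\omega_m)^{k+1}\mathcal E(\omega_mz)\pmod{\mathbb C[1/z]}.\tag{3.1}$$
The Borel transform of $\varphi_M^{(k)}$ is holomorphic in $|\xi|<2\pi M$. Hence
$$\text{the coefficient of }z^{-\nu}\text{ in }\varphi_M^{(k)}\text{ is }O_{k,M}(\nu!\,M^{-\nu}).\tag{3.2}$$

### 3.2 Gevrey algebras

Fix an integer $\kappa\ge1$. For $\rho>0$, let $B_\rho\subset\mathbb C[[t]]$ be the Banach algebra with norm
$$\Big\|\sum a_\nu t^\nu\Big\|_\rho=\sum|a_\nu|\,\rho^\nu/\nu!^{1/\kappa}.$$
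It contains all convergent series. The element $t$ has spectral radius zero, and polynomials are dense. So every $g\in B_\rho$ with $g(0)=0$ has spectral radius zero.

Let $B_\rho\{Y\}$ be the ring of series $\sum h_\alpha Y^\alpha$, in finitely many variables, with $\|h_\alpha\|_\rho\le C^{|\alpha|+1}$ for some $C$. Elements of $B_\rho$ without constant term can be substituted for $Y$, and the result lies in $B_\rho$. Likewise, $B_\rho\{Y\}$ is stable under translating $Y$ by such elements. In particular $B_\rho$ is closed under holomorphic operations, including the inversion of $g$ when $g(0)\neq0$.

Put
$$G_\rho=\bigcup_{\rho'>\rho}B_{\rho'},\qquad \mathbb G_\rho=G_\rho[1/t],\qquad G_\infty=\bigcap_\rho B_\rho .$$
The ring $G_\rho$ is stable under $d/dt$, and under division by $t$ of elements without constant term. So $\mathbb G_\rho$ is a differential subfield of $\mathbb C((t))$, and $\mathbb G_\rho\cap\mathbb C[[t]]=G_\rho$. The elements of $G_\infty$ are the series *of Gevrey type zero*.

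**Lemma 3.1.** *Let $1/z=t^\mu(c+Y)$, where $\mu\ge\kappa$ is an integer and $c\in\mathbb C^\times$. If $M>\rho^\mu|c|$, then $\varphi_M^{(k)}(z)\in B_\rho\{Y\}$ for all $k$. If $\mu>\kappa$, this holds for every $M\ge1$.*

*Proof.* Since $(\mu\nu)!\ge\nu!^\mu$, we have $\|t^{\mu\nu}\|_\rho\le\rho^{\mu\nu}\nu!^{-\mu/\kappa}$. So in both cases $\sum_\nu\nu!M^{-\nu}\|t^{\mu\nu}\|_\rho(|c|+\varepsilon)^\nu$ converges for small $\varepsilon>0$. Now apply (3.2). ∎

The next lemma uses Tougeron's form of the implicit function theorem. Its point is that the loss in $\rho$ is arbitrarily small, whatever the equations are.

**Lemma 3.2.** *Let $H\in B_\rho\{Y_1,\dots,Y_N\}^N$ and $\eta\in(t\mathbb C[[t]])^N$ satisfy $H(\eta)=0$ and $\det H'(\eta)\ne0$. Then $\eta\in B_\sigma^N$ for all $\sigma<\rho$.*

*Proof.* Let $e$ be the order of $\det H'(\eta)$, and choose a polynomial vector $P\equiv\eta\bmod t^{2e+2}$. Then $t^{2e+2}$ divides $H(P)$, and $\det H'(P)=t^eg$ with $g(0)\ne0$. Write
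$$H(P+t^{e+1}Z)=H(P)+t^{e+1}H'(P)Z+t^{2e+2}Q(Z),\qquad Q\in B_\rho\{Z\}^N .$$
Multiply by the adjugate of $H'(P)$ and divide by $t^{2e+1}g$. This shows that $(\eta-P)/t^{e+1}$ solves an equation $Z=t\Phi(Z)$ with $\Phi\in B_\sigma\{Z\}^N$. That equation has a unique solution in $(t\mathbb C[[t]])^N$.

For a scalar variable $\lambda$, the equation $Z=\lambda\Phi(Z)$ has a formal solution $\sum_{\nu\ge1}Z_\nu\lambda^\nu$ with $Z_\nu\in B_\sigma^N$. Replacing the coefficients of $\Phi$ by their norms gives a convergent majorant, so $\|Z_\nu\|_\sigma\le C^\nu$. Since $t$ has spectral radius zero, $\sum Z_\nu t^\nu$ lies in $B_\sigma^N$. It is the unique solution above. ∎

Let $\mathcal P$ be the set of polynomials in $1/t$ of degree exactly $\kappa$ with no constant term.

**Lemma 3.3.**

1. *If $u\in\mathcal P$ and $\delta\in G_\rho$, then $\mathcal E(u+\delta)-e^{-\delta}\mathcal E(u)\in G_\rho$.*
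2. *If $u\in\mathcal P$, then $\mathcal E(u)\notin\mathbb G_\rho$ for all large $\rho$.*
3. *For each $\rho$, those $\mathcal E(u)$, $u\in\mathcal P$, that are not in $\mathbb G_\rho$ are algebraically independent over $\mathbb G_\rho$.*

*Proof.* (1) Differentiation in $\delta$ gives the following identity of formal series in $1/u$:
$$e^\delta\mathcal E(u+\delta)-\mathcal E(u)=\int_0^\delta\frac{e^\sigma\,d\sigma}{u+\sigma}.$$
The right side is holomorphic in $(\delta,1/u)$ near $(\delta(0),0)$, so it lies in $G_\rho$.

(2) Make a convergent change of variable $t=\tau g(\tau)$ such that $u=\tau^{-\kappa}$. It preserves $G_\infty$, because $\|f(\tau g)\|_\sigma\le\|f\|_{\sigma\|g\|_\sigma}$. Now $\mathcal E(u)=\sum_{\nu\ge1}(\nu-1)!\,\tau^{\kappa\nu}$. Since $(\kappa\nu)!\le\kappa^{\kappa\nu}\nu!^\kappa$, its norm is infinite when $\sigma^\kappa>\kappa$. So $\mathcal E(u)\notin G_\infty$.

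(3) This is the Kolchin–Ostrowski argument. First note that if $g\in\mathbb C((t))$ has a pole, then $y'=g'y$ has no nonzero solution in $\mathbb C((t))$, because $y'/y$ has at most a simple pole.

Suppose finitely many of these series satisfy a nonzero relation $P\in\mathbb G_\rho[(X_u)]$. Choose $P$ monic, with leading monomial $X^\alpha$ as small as possible in a graded monomial order. Extend $d/dt$ to a derivation $D$ of the polynomial ring by $DX_u=-u'X_u+u'/u$. Then $DP+(\sum\alpha_uu')P$ is a relation involving only smaller monomials, so it is zero.

Fix $u$ with $\alpha_u>0$, and apply to $P$ the partial derivative whose multi-index is $\alpha$ with $\alpha_u$ lowered by one. The result is $Q=\beta_0+\sum_v\beta_vX_v$, with $\beta_u\ne0$. The rule $\partial_vD=D\partial_v-v'\partial_v$ gives $DQ=-u'Q$.

Comparing coefficients gives $\beta_v'=(v-u)'\beta_v$, so $\beta_v=0$ for $v\ne u$. The value $\beta_0+\beta_u\mathcal E(u)$ of $Q$ solves $y'=-u'y$, so it is zero. Hence $\mathcal E(u)\in\mathbb G_\rho$, a contradiction. ∎

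### 3.3 The lattice argument

**Proposition 3.4.** *Let $z_1,\dots,z_n\in G_\infty[1/t]$ be a reduced tuple, each member having a pole of order exactly $\kappa$. Then $J_\varphi(z)$ is algebraically independent over the field $G_\infty[1/t]$.*

*Proof.* Fix $K$. For $m\neq0$, write $\omega_mz_j=u_{jm}+\delta_{jm}$ with $u_{jm}\in\mathcal P$ and $\delta_{jm}\in G_\infty$. Form a matrix with rows indexed by $u\in\mathcal P$ and columns indexed by the pairs $(j,k)$ with $k<K$. Its entry is $(-\omega_m)^{k+1}e^{-\delta_{jm}}$ if $u=u_{jm}$ for some (necessarily unique) $m$, and is $0$ otherwise.

We claim that the columns are linearly independent over $\mathbb C((t))$. Suppose $(a_{jk})$ is a nontrivial relation, and put $P_j(X)=\sum_ka_{jk}(-2\pi iX)^{k+1}$. We may assume $P_1\ne0$.

Let $I$ be the set of $j$ for which some $r_j\in\mathbb Q^\times$ satisfies $\varepsilon_j:=r_jz_j-z_1\in\mathbb C[[t]]$. The row $u_{1m}$ gives
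$$\sum_{j\in I}\mathbf 1_{mr_j\in\mathbb Z}\;P_j(mr_j)\,\big(e^{-2\pi i\varepsilon_j}\big)^m=0\qquad(m\ge1).$$
If $d_j$ is the denominator of $r_j$, the indicator is the average of $\xi^m$ over the $d_j$-th roots of unity $\xi$. So the left side is an exponential polynomial in $m$, with bases $\xi e^{-2\pi i\varepsilon_j}$.

Suppose such a base equals $1$ for some $j\ne1$. Then $\varepsilon_j\in\mathbb Q$. As the tuple is reduced, $r_j=1$ and $\varepsilon_j\notin\mathbb Z$. But then $\xi=1$ and the base is not $1$. So the base $1$ has coefficient $P_1(m)\neq0$. This contradicts the linear independence of the sequences $m^k\lambda^m$ in characteristic zero, and proves the claim.

Choose a finite set $\mathcal P_0$ of rows on which the matrix has full column rank. By Lemma 3.3(2), choose $\rho$ with $\mathcal E(u)\notin\mathbb G_\rho$ for all $u\in\mathcal P_0$. Then choose $M$ so large that all $\varphi_M^{(k)}(z_j)$ lie in $G_\rho$ (Lemma 3.1), and that $u_{jm}\in\mathcal P_0$ implies $|m|<M$. By (3.1) and Lemma 3.3(1),
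$$\varphi^{(k)}(z_j)\equiv\sum_{0<|m|<M}(-\omega_m)^{k+1}e^{-\delta_{jm}}\,\mathcal E(u_{jm})\pmod{\mathbb G_\rho}.$$
By Lemma 3.3(3), these are affine forms over $\mathbb G_\rho$ in algebraically independent elements. For $k<K$ their linear parts are independent, by the choice of $\mathcal P_0$. So these jets are algebraically independent over $\mathbb G_\rho\supset G_\infty[1/t]$. ∎

## 4. The formal theorem

Let $x=(x_1,\dots,x_n)$ and $y$ be finite tuples of variables. Put $z_j=1/x_j$ and $R=\mathbb C[[x,y]][z_1,\dots,z_n]$. Write $\mathbb C\{y\}$ for the ring of convergent series.

**Theorem 4.1.** *Let $\mathfrak p$ be a prime of $R$ such that $z$ is reduced in $\operatorname{Frac}(R/\mathfrak p)$. Then, in this field, $J_\varphi(z)$ is almost independent over the fraction field of the image of $\mathbb C\{y\}$.*

*Proof.* We use induction on $n$, the case $n=0$ being empty. Call a prime of $R$ *bad* if the conclusion fails for it.

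**Step 1: two properties of bad primes.** Consider the map $\mathbb C\{y\}[W_{jk}:k<K]\to R/\mathfrak p$ with $W_{jk}\mapsto\varphi^{(k)}(z_j)$. By the dimension formula for flat extensions [Mat, Theorem 15.1], the height of its kernel is $\operatorname{ht}(\mathfrak p\cap\mathbb C\{y\})$ plus the defect of these $nK$ jets. So $\mathfrak p$ is bad exactly when these heights are unbounded in $K$. Therefore *a prime containing a bad prime is bad.*

Let $A_M\subset R$ be the ring generated by $\mathbb C\{y\}$, the $x_j^{\pm1}$ and $J_{\varphi_M}(z)$. It is stable under partial derivatives. By (3.1) and (A3), we may replace $\varphi$ by $\varphi_M$ in the definition of badness. So, *for each $M$, whether $\mathfrak p$ is bad depends only on $\mathfrak p\cap A_M$.*

Suppose the given $\mathfrak p$ is bad. Reducedness passes to smaller primes, so we may assume that $\mathfrak p$ is a minimal bad prime. Let $r$ be its height, $N$ the total number of variables, and $d=N-r\ge1$.

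Choose linear coordinates $X_1,\dots,X_N$ such that the image $\bar R$ of $\mathbb C[[x,y]]$ in $R/\mathfrak p$ is a finite extension of $\mathbb C[[X_1,\dots,X_d]]$. The minimal polynomials of $X_{d+1},\dots,X_N$ give $r$ elements of $\mathfrak p$ whose Jacobian determinant in these variables is not in $\mathfrak p$. They form a regular system of parameters of the regular local ring $R_{\mathfrak p}$.

It follows that $r$ elements of $\mathfrak p$ form such a system exactly when their Jacobian matrix has rank $r$ modulo $\mathfrak p$. In that case their minor in $X_{d+1},\dots,X_N$ is not in $\mathfrak p$.

**Step 2: each $A_M$ contains a regular system of parameters of $R_{\mathfrak p}$.** We adapt Wilkie's desingularization argument [Wi]. Choose $h_1,\dots,h_e\in\mathfrak p\cap A_M$ with Jacobian rank $e$ modulo $\mathfrak p$, and with $e$ maximal. Let $X_I$ be $e$ variables giving a minor outside $\mathfrak p$. For $l\notin I$, define a derivation by
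$$D_lg=\det\frac{\partial(h_1,\dots,h_e,g)}{\partial(X_I,X_l)}.$$
It kills each $h_a$. By the maximality of $e$, it preserves $\mathfrak p\cap A_M$.

Complete $h$ to a regular system of parameters $(h,g_1,\dots,g_{r-e})$. Then $S=R_{\mathfrak p}/(h)$ is a regular local ring with parameters $g_a$, and the $D_l$ act on it. The matrix $(D_lg_a)$ has rank $r-e$ modulo $\mathfrak p$. So there are $S$-linear combinations $D'_a$ of the $D_l$ with $D'_ag_b=\delta_{ab}$.

The $D'_a$ act on initial forms as partial derivatives. Hence, for any nonzero element of positive order, some $D'_a$ lowers its order by one. A proper ideal of $S$ that is stable under the $D'_a$ must therefore be zero.

This applies to $(\mathfrak p\cap A_M)S$. So the prime $\mathfrak q=\ker(R\to S)\subset\mathfrak p$ satisfies $\mathfrak q\cap A_M=\mathfrak p\cap A_M$, and is bad. By minimality $\mathfrak q=\mathfrak p$, so $e=r$.

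Denote this system by $h^M$, and its minor in $X_{d+1},\dots,X_N$ by $\Delta_M\notin\mathfrak p$.

**Step 3: one curve for all $M$.** Consider the following countably many elements: the $\Delta_M$, the $x_j$, and those $z_l-az_j-b$ with $a,b\in\mathbb Q$ that are not in $\mathfrak p$. Multiply each by a monomial in $x$ to obtain a nonzero element of $\bar R$. By integrality, each of these divides a nonzero element of $\mathbb C[[X_1,\dots,X_d]]$.

Choose $\lambda\in\mathbb C^d$ at which none of the lowest homogeneous parts of these latter series vanishes. The homomorphism $X_l\mapsto\lambda_l\tau$ $(l\le d)$ extends to the finite extension $\bar R$, with values in an algebraic closure of $\mathbb C((\tau))$. By Puiseux's theorem its image lies in $\mathbb C[[t]]$, where $t^{q}=\tau$ for some $q\ge1$.

We obtain a formal curve $\gamma(t)=(x(t),y(t))$ through the origin on which $\mathfrak p$ vanishes. Along it all $x_j$ and all $\Delta_M$ are nonzero, and the tuple $z(t)$ is reduced. Write
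$$x_j(t)=t^{\kappa_j}(c_j+\eta_j(t)),\qquad c_j\ne0,\quad\eta_j(0)=0,$$
and use the Gevrey algebras with $\kappa=\min\kappa_j$.

Given $\rho$, take $M>\max_j\rho^{\kappa_j}|c_j|$. The curve solves the $N$ equations
$$h^M=0,\qquad X_l=\lambda_lt^{q}\quad(l\le d).$$
Regard them as equations in the unknowns $Y=(\eta,y)$. By Lemma 3.1, after multiplication by a power of $t$ they lie in $B_\rho\{Y\}$. Their Jacobian determinant at the solution is a nonzero constant times a power of $t$ times $\Delta_M(\gamma)$. So Lemma 3.2 applies. Since $\rho$ was arbitrary, *all coordinates of $\gamma$ lie in $G_\infty$.*

**Step 4: the contradiction.** Call $j$ *slow* if $\kappa_j=\kappa$, and *fast* otherwise. Along $\gamma$, the ring $G_\infty$ contains the image of $\mathbb C\{y\}$. By the last assertion of Lemma 3.1, it also contains all the fast jets of $\varphi$.

There are fewer than $n$ fast indices. By induction, the fast jets are almost independent over the fraction field of the image of $\mathbb C\{y\}$. By Proposition 3.4, the slow jets are algebraically independent over $G_\infty[1/t]$. By (A2), the kernel of $R\to\mathbb C((t))$ is not bad. But it contains $\mathfrak p$, contradicting Step 1. ∎

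## 5. Points at infinity

Let ${}^*\mathbb C$ be the ultrapower of $\mathbb C$ along a nonprincipal ultrafilter on $\mathbb N$. Functions extend to it termwise. An element is *finite* if its modulus is bounded by an ordinary integer, and *infinite* otherwise. A finite element $a$ differs from a unique complex number $\operatorname{st}(a)$ by an infinitesimal.

Fix a finite tuple $y$ of infinitesimals. Let $\mathcal A\subset{}^*\mathbb C$ be the image of $\mathbb C\{y\}$ under evaluation, and let $\mathcal F=\operatorname{Frac}\mathcal A$.

**Theorem 5.1.** *Let $z_1,\dots,z_n\in{}^*\mathbb C$ be a reduced tuple of infinite elements with $\sin\pi z_j\ne0$. Let $s\in{}^*\mathbb C$ have positive infinite real part. Then $(J_T(z),J_\zeta(s))$ is almost independent over $\mathcal F$.*

We use two standard facts about valuations.

- **(V1)** In an extension $L'/L$ of valued fields, the rational rank of the quotient of value groups, plus the transcendence degree of the residue field extension, is at most $\operatorname{trdeg}(L'/L)$. See [Bo, VI, §10.3].
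- **(V2)** Let $A$ be a Noetherian domain of finite dimension contained in a valuation ring. On $\operatorname{Frac}A$ the valuation has finite rational rank, and its residue field has finite transcendence degree over the fraction field of the image of $A$. This is Abhyankar's inequality [Ab, Theorem 1], applied to the localization of $A$ at the centre of the valuation.

*Proof of Theorem 5.1.*

**Step 1: normalization.** Put $z_j$ and $z_l$ in the same class if $z_l-az_j-b$ is infinitesimal for some $a,b\in\mathbb Q$. In a class with representative $z_*$, write uniquely $z_j=a_jz_*+b_j+\varepsilon_j$, with $a_j,b_j$ rational and $\varepsilon_j$ infinitesimal. Choose a nonzero integer $q$ such that every $q_j=qa_j$ is an integer and $\operatorname{Re}(z_*/q)\ge0$. Put
$$w_j=\frac{z_j-b_j}{q_j}=\frac{z_*}q+\frac{\varepsilon_j}{q_j},\qquad S_j=\{w_j+r:0\le r<1,\ q_jr-b_j\in\mathbb Z\}.$$

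The sets $S_j$ are pairwise disjoint. Indeed, if $S_j$ meets $S_l$ with $j\neq l$, then $z_j$ and $z_l$ are related, so $z_l-z_j\in\mathbb Q\setminus\mathbb Z$. Then $q_j=q_l$, $w_j=w_l$ and $b_l-b_j\notin\mathbb Z$, which makes the two sets disjoint after all.

Let $S=\bigcup S_j$. By (2.1) and (A3), it suffices to show that $(J_T(S),J_\zeta(s))$ is almost independent over $\mathcal F$. Every $v\in S$ is infinite with $\operatorname{Re}v>-1$. Moreover, for $v,v'\in S$ and $a,b\in\mathbb Q$,
$$v'-av-b\ \text{ infinitesimal}\quad\Longrightarrow\quad a=1,\ |b|<1.\tag{5.1}$$

**Step 2: scales.** For positive infinite $\Lambda$, the set
$$O(\Lambda)=\{a:|a|\le\Lambda^N\text{ for some }N\in\mathbb N\}$$
is a valuation ring of ${}^*\mathbb C$. Its maximal ideal consists of the $a$ with $|a|\le\Lambda^{-N}$ for all $N$. Its residue field, Robinson's asymptotic field, carries the real valuation $-\operatorname{st}(\log|a|/\log\Lambda)$. By countable saturation of the ultrapower, it is complete for this valuation.

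List the distinct rings among the $O(|v|)$, $v\in S$, and $O(e^{\operatorname{Re}s})$ as $O_1\subsetneq\dots\subsetneq O_h$. This assigns a *level* in $\{1,\dots,h\}$ to each $v$, to $s$, and to their jets. Let $O_0$ be the ring of finite elements. We use the following notation.

- $\mathfrak m_\ell$ and $\mathbf k_\ell$ are the maximal ideal and the residue field of $O_\ell$.
- $\operatorname{res}_\ell F\subset\mathbf k_\ell$ is the residue field of a subfield $F\subset{}^*\mathbb C$.
- $C_\ell$ is the fraction field of the image of $\mathcal A$ in $\mathbf k_\ell$.
- $\nu_\ell$ is the valuation of $\mathbf k_\ell$ with ring $O_{\ell-1}/\mathfrak m_\ell$. The residue field of $\operatorname{res}_\ell F$ under $\nu_\ell$ is $\operatorname{res}_{\ell-1}F$.

Put $F_h=\mathcal F(S)$, and let $F_{\ell-1}$ be generated over $F_\ell$ by the jets of level $\ell$. Consider the statement
$$\operatorname{trdeg}(\operatorname{res}_\ell F_\ell/C_\ell)<\infty.\tag{5.2}$$
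It holds for $\ell=h$ by (V2) and (V1). Assume it holds for some $\ell\geq1$. We shall show that the jets of level $\ell$ are almost independent over $F_\ell$, and that (5.2) holds for $\ell-1$. The theorem then follows from (A2).

**Step 3: the jets of $T$ at level $\ell$.** Group the elements of $S$ of level $\ell$ into *clusters* by congruence modulo $\mathfrak m_\ell$, and choose representatives $v_j$. (There may be none.) By (5.1), their residues $\bar v_j$ form a reduced tuple.

By completeness, $x_j\mapsto1/\bar v_j$ extends the evaluation map $\mathbb C\{y\}\to\mathbf k_\ell$ to a homomorphism
$$\operatorname{ev}:\mathbb C\{y\}[[x]]\to\mathbf k_\ell .$$
By Stirling's formula, it sends $\varphi^{(k)}(1/x_j)$ to the residue of $T^{(k)}(v_j)$.

The ring $\mathbb C\{y\}[[x]]$ is Noetherian and local, with completion $\mathbb C[[x,y]]$. By faithful flatness, $\ker(\operatorname{ev})$ is the contraction of a prime of $\mathbb C[[x,y]]$, and that prime contains no $x_j$. Theorem 4.1 now shows that the residues of the $T^{(k)}(v_j)$ are almost independent over $C_\ell$. By (5.2), they are almost independent over $\operatorname{res}_\ell F_\ell$. Let $c_0$ bound their defect over that field.

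To separate the members of a cluster we use divided differences. Suppose the cluster of $v_j$ has $c$ elements, and repeat them cyclically to form a sequence $t_0,t_1,\dots$. Over $\mathbb Q(S)$, the Hermite divided differences $T[t_0,\dots,t_k]$ with $k<cK$ are an invertible linear transform of the jets of order $<K$ at these $c$ elements. Since $T^{(k+1)}$ is bounded near $v_j$, the Hermite–Genocchi integral formula gives
$$T[t_0,\dots,t_k]\equiv T^{(k)}(v_j)/k!\pmod{\mathfrak m_\ell}.$$

Let $N_K$ be the number of $T$-jets of level $\ell$ and order $<K$, and let $F^K$ be the field they generate over $F_\ell$. This field is also generated by $N_K$ divided differences. Their residues lie in the image of $\operatorname{ev}$ and have transcendence degree at least $N_K-c_0$ over $\operatorname{res}_\ell F_\ell$. By (V1),
$$N_K-c_0\le\operatorname{trdeg}(\operatorname{res}_\ell F^K/\operatorname{res}_\ell F_\ell)\le\operatorname{trdeg}(F^K/F_\ell)\le N_K .$$
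So the $T$-jets of level $\ell$ are almost independent over $F_\ell$. Also, $\operatorname{res}_\ell F^K$ has transcendence degree at most $c_0$ over the field generated by $\operatorname{res}_\ell F_\ell$ and these residues.

Put $F'=\bigcup_KF^K$ and $L=\operatorname{Frac}(\operatorname{im}\operatorname{ev})$. By the last sentence and (5.2), the compositum $L\cdot\operatorname{res}_\ell F'$ has finite transcendence degree over $L$. The image of $\operatorname{ev}$ lies in the valuation ring of $\nu_\ell$. It has the same image in $\mathbf k_{\ell-1}$ as $\mathcal A$ does, because each $x_j$ maps to $0$ there. Hence (V2) and (V1) give
$$\nu_\ell\text{ has finite rational rank on }\operatorname{res}_\ell F',\qquad\operatorname{trdeg}(\operatorname{res}_{\ell-1}F'/C_{\ell-1})<\infty.\tag{5.3}$$
If $s$ does not have level $\ell$, then $F_{\ell-1}=F'$ and the induction step is complete.

**Step 4: the jets of ζ.** Suppose $s$ has level $\ell$, and put $\sigma=\operatorname{Re}s$. Let $p_1,\dots,p_K$ be the first $K$ primes, and put $X_j=p_j^{-s}$. For $1\le k\le K$, the Dirichlet series gives
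$$\xi_k:=(-1)^k\zeta^{(k)}(s)=P_k(X)+O\big((p_K+1)^{-\sigma}\big),$$
where $P_k$ is the polynomial in $X$ obtained from $\sum_{2\le m\le p_K}(\log m)^km^{-s}$ by factoring each $m$.

The map $P=(P_1,\dots,P_K)$ fixes $0$. Its linear part $((\log p_j)^k)$ is invertible, by Vandermonde's formula. Let $Q$ be the Taylor polynomial of degree $p_K$ of its local inverse. Since $\xi=O(2^{-\sigma})$, we get
$$Q_j(\xi)=p_j^{-s}+O\big((p_K+1)^{-\sigma}\big).$$
So a nontrivial Laurent monomial in the $Q_j(\xi)$ has modulus $(1+o(1))e^{\lambda\sigma}$, with $\lambda$ a nonzero real number. Such an element is a unit of $O_\ell$ but not of $O_{\ell-1}$. The residues of $Q_1(\xi),\dots,Q_K(\xi)$ therefore have $\mathbb Q$-linearly independent $\nu_\ell$-values.

Let $c_1$ be the rational rank in (5.3). Put $F''_K=F'(\xi_1,\dots,\xi_K)$ and $e_K=\operatorname{trdeg}(\operatorname{res}_{\ell-1}F''_K/\operatorname{res}_{\ell-1}F')$. Applying (V1) twice gives
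$$K-c_1+e_K\le\operatorname{trdeg}(\operatorname{res}_\ell F''_K/\operatorname{res}_\ell F')\le\operatorname{trdeg}(F''_K/F')\le K .$$
Thus $J_\zeta(s)$ is almost independent over $F'$, and $e_K\le c_1$ for all $K$. Adjoining $\zeta(s)$ itself raises the residual transcendence degree by at most one. Together with (5.3), this gives (5.2) for $\ell-1$ and completes the induction. ∎

## 6. Proof of the main results

**Proposition 6.1.** *Let $z,s$ be as in Theorem 1.1, with $z$ free. Then $(J_T(z),J_\zeta(s))$ is almost independent over $\mathbb C$.*

*Proof.* By (2.1), freeness and (A3), we may replace $z$ by the tuple of all the distinct $w+r$ that occur in (2.1), with one $w$ for each class. So we may assume that $z$ is reduced.

Put $z_0=s$, $f_0=\zeta$, and $f_j=T$ for $j\ge1$. Suppose the proposition fails. Choose a minimal set $I\subset\{0,\dots,n\}$ such that the jets $f_j^{(k)}(z_j)$, $j\in I$, are not almost independent over $\mathbb C$. Choose a countable field $\Bbbk\subset\mathbb C$ over which every finite subfamily of these jets has the same transcendence degree as over $\mathbb C$.

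Let $Y\subset\mathbb C^I$ be the smallest closed analytic set containing the image of $(z_j)_{j\in I}$. It is irreducible, because $U$ is connected. It has positive dimension, so it is unbounded.

For each polynomial $P$ over $\Bbbk$ in the coordinates and their jets, choose $N\ge1$ such that
$$g_P(Z)=P\big(Z,(f_j^{(k)}(Z_j))\big)\prod_{j\in I}\sin^N(\pi Z_j)$$
is entire. Then $g_P$ vanishes on $Y$ exactly when $P$ is a relation among our functions on $U$.

Remove from $Y$ the zeros of all those $g_P$ that do not vanish identically on it, including $g_1$. By Baire's theorem, the remaining set $Y^\circ$ is dense in $Y$. At each point of $Y^\circ$ no coordinate is an integer, and the coordinates and jets satisfy exactly the same relations over $\Bbbk$ as the functions do.

Choose a sequence in $Y^\circ$ tending to infinity. If $0\in I$, we can arrange that along it either $Z_0$ is bounded or $\operatorname{Re}Z_0\to+\infty$. Indeed, if $Z_0:Y\to\mathbb C$ is not proper, the first option is available. If it is proper, its image is both closed and open, so it is surjective and the second option is available. In either case, density lets us move the sequence into $Y^\circ$.

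The sequence defines a point $a\in({}^*\mathbb C)^I$ with the same relations over $\Bbbk$. In particular its coordinates of index $j\ge1$ form a reduced tuple. At least one coordinate of $a$ is infinite.

Let $y$ consist of the elements $a_j-\operatorname{st}(a_j)$ for the finite coordinates $a_j$. The jets at the finite coordinates lie in $\mathcal F$, since the $f_j$ are meromorphic. By the minimality of $I$, they are almost independent over $\Bbbk$. By Theorem 5.1, the jets at the infinite coordinates are almost independent over $\mathcal F$. (If no infinite coordinate has index $0$, apply that theorem with any admissible $s$.)

By (A2), all the jets at $a$ are almost independent over $\Bbbk$. The same then holds for the functions over $\Bbbk$, and hence over $\mathbb C$. This is a contradiction. ∎

It remains to turn a bounded defect into the exact inequality. We use Kähler differentials, as in [Ax].

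**Proof of Theorem 1.1.** The functions $\Gamma,\Gamma',\dots,\Gamma^{(K+1)}$ generate the same field as $\Gamma,\Gamma',T,\dots,T^{(K-1)}$. So, when $z$ is free, $(J_\Gamma(z),J_\zeta(s))$ is almost independent over $\mathbb C$ by Proposition 6.1.

Now put $z_0=s$, $f_0=\zeta$, and $f_j=\Gamma$ for $j\ge1$. Let $\mathcal M$ be the field of meromorphic functions on $U$, and let $\Omega=\Omega_{\mathcal M/\mathbb C}$ be its module of Kähler differentials. The transcendence degree of a finite subset of $\mathcal M$ equals the dimension of the $\mathcal M$-span of its differentials. Define
$$\theta_{jk}=d\big(f_j^{(k)}(z_j)\big)-f_j^{(k+1)}(z_j)\,dz_j,\qquad\alpha_l=e^{-u_l}d(e^{u_l})-du_l .$$
For a constant vector field $D$, the Lie derivative $L_D(a\,db)=(Da)\,db+a\,d(Db)$ satisfies
$$L_D\theta_{jk}=(Dz_j)\,\theta_{j,k+1},\qquad L_D\alpha_l=0 .$$
Choose $D$ with $Dz_j\ne0$ for all $j$.

*The $\theta_{jk}$ are linearly independent over $\mathcal M$.* Suppose there is a nontrivial relation whose highest order is $k_0$. Applying $L_D$ repeatedly gives relations of highest order exactly $k_0+1,k_0+2,\dots$. So there are at least $K-k_0$ independent relations among the $\theta_{jk}$ with $k<K$. The differentials of the jets of order $<K$ lie in the span of these forms and the $dz_j$. Hence those jets have defect at least $K-k_0-(n+1)$, contradicting almost independence.

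*The $\alpha_l$ are linearly independent over $\mathcal M$.* Take a shortest relation, with one coefficient equal to $1$. Applying the Lie derivatives of the coordinate vector fields shows that all its coefficients are constant. Write them as integer combinations of $\mathbb Q$-linearly independent numbers $\gamma_b$, each of which occurs. The relation becomes $\sum\gamma_b\,dv_b/v_b=dg$, where $g\in\mathcal M$ and each $v_b$ is the exponential of a nontrivial integer combination of the $u_l$. By [Ro, Proposition 4], such an identity forces each $v_b$ to be algebraic over $\mathbb C$. This contradicts the hypothesis on $u$.

*The two families are jointly independent.* The span of the $\alpha_l$ is finite-dimensional and stable under $L_D$. The $L_D$-iterates of a nonzero combination of the $\theta_{jk}$ span an infinite-dimensional space. So the two spans meet only in $0$.

Let $W$ be the span of the differentials of the generators in Theorem 1.1. It contains the $(n+1)K+p$ independent forms $\theta_{jk}$ $(k<K)$ and $\alpha_l$. By the chain rule, these lie in the kernel of the linear map $\Omega\to\mathcal M^d$, $dg\mapsto\nabla g$. The image of $W$ under this map has dimension at least $\operatorname{rank}(z,s,u)$. This proves the inequality.

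Finally, suppose $z$ is not free. For every $k$, formula (2.1) then gives a nontrivial rational linear combination of the $T^{(k)}(z_j)$ lying in one fixed finitely generated extension of $\mathbb C$. So the transcendence degree in the theorem is at most $nK+O(1)$, and the inequality fails for large $K$. ∎

**Proof of Corollary 1.2.** Suppose the coordinates $z_j$ are nonconstant and pairwise unrelated on $Z$. Apply Theorem 1.1, without ζ and with $K=1$ and $p=0$, on a chart of the smooth locus of $Z$. There $\operatorname{rank}(z)=\dim Z$, so $\dim V\ge n+\dim Z$. ∎

**Proof of Corollary 1.3.** Consider all $n$, all varieties $V\subset\mathbb C^{2n}$ defined over $\mathbb Q$, and all irreducible components $Z$ of the intersection of $V$ with the graph. There are countably many such $Z$. Let $\Sigma$ consist of the integers together with the values of those coordinates $z_j$ that are constant on some $Z$.

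Given a pairwise unrelated tuple $z$ with entries outside $\Sigma$, let $V$ be the $\mathbb Q$-Zariski closure of $(z,\Gamma(z))$. Its dimension is the transcendence degree in (1.1). Let $Z$ be a component through this point. No $z_j$ is constant on $Z$, so $\dim Z\ge1$, and no two coordinates are related on $Z$. Corollary 1.2 gives $\dim V\ge n+1$. ∎

This deduction is modelled on Kirby's for the exponential function [Ki].

**Proof of Corollary 1.4.** Suppose there is a nontrivial differential relation. Its coefficients, the $z_j$ and $s$ generate a differential field $F$ of finite transcendence degree over $\mathbb C$. Over $F$, the derivatives of order $<K$ of the $n+1$ composite functions generate the same field as the $\Gamma^{(k)}(z_j)$ and $\zeta^{(k)}(s)$ with $k<K$. The relation and its derivatives bound the transcendence degree of this field by $nK+O(1)$. For large $K$ this contradicts Theorem 1.1. ∎

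## References

- **[Ab]** S. Abhyankar, On the valuations centered in a local domain, *Amer. J. Math.* 78 (1956), 321–348.
- **[Ax]** J. Ax, On Schanuel's conjectures, *Ann. of Math.* 93 (1971), 252–268.
- **[Bo]** N. Bourbaki, *Commutative Algebra*, Chapters 1–7, Springer, 1989.
- **[DP]** L. Di Vizio and F. Pellarin, The Carlitz module and an Ax–Lindemann–Weierstrass theorem related to Euler's gamma function, arXiv:2508.21237.
- **[EP]** S. Eterović and A. Padgett, Some equations involving the Gamma function, arXiv:2310.01658.
- **[EPZ]** S. Eterović, A. Padgett and R. Zhao, Bialgebraic varieties of the Gamma function, arXiv:2509.24982.
- **[Ha]** C. Hardouin, Hypertranscendance des systèmes aux différences diagonaux, *Compos. Math.* 144 (2008), 565–581.
- **[HL]** Q. Han and J. Liu, Algebraic differential independence regarding the Riemann ζ-function and the Euler Γ-function, arXiv:1811.04188.
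- **[Ki]** J. Kirby, Exponential algebraicity in exponential fields, *Bull. Lond. Math. Soc.* 42 (2010), 879–890.
- **[Lü]** F. Lü, On algebraic differential equations of gamma function and Riemann zeta function, *Ann. Acad. Sci. Fenn. Math.* 44 (2019), 1031–1040.
- **[LY]** B. Q. Li and Z. Ye, Algebraic differential equations concerning the Riemann zeta function and the Euler gamma function, *Indiana Univ. Math. J.* 59 (2010).
- **[Ma]** L. Markus, Differential independence of Γ and ζ, *J. Dynam. Differential Equations* 19 (2007), 133–154.
- **[Mat]** H. Matsumura, *Commutative Ring Theory*, Cambridge University Press, 1986.
- **[Ro]** M. Rosenlicht, On Liouville's theory of elementary functions, *Pacific J. Math.* 65 (1976), 485–492.
- **[RSS]** J.-P. Rolin, F. Sanz and R. Schäfke, Quasianalytic solutions of differential equations and o-minimal structures, arXiv:math/0505073.
- **[Sh]** A. Sheth, Real geometric transcendence for the Gamma function, arXiv:2605.15117.
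- **[Wi]** A. J. Wilkie, Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function, *J. Amer. Math. Soc.* 9 (1996), 1051–1094.
- **[WLL]** Q. Wang, M. Liu and N. Li, On algebraic differential equations concerning the Riemann-zeta function and the Euler-gamma function, arXiv:2005.02707.
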